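\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
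\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Xb}{\overline{X}}

\begin{document}
\sloppy
\title[A converse to the Morales-Ramis-Sim\'o theorem]{Liouville integrability: a converse to the Morales-Ramis-Sim\'o theorem along a generic solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a particle moving in the plane in an arbitrary complex rational potential. We prove that the Morales-Ramis-Sim\'o condition, tested along a generic solution, characterizes integrability: the third variational equation has an abelian Lie algebra if and only if there is a second first integral with rational differential. For algebraic Hamiltonian systems with $n$ degrees of freedom, we prove that the variational equation of order $n(n+1)(2n-1)$ along a generic solution decides the condition at all orders.
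\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H$ be a rational Hamiltonian with $n$ degrees of freedom, with equations of motion
$$(X_H):\qquad \dot q_i=\frac{\partial H}{\partial p_i},\qquad \dot p_i=-\frac{\partial H}{\partial q_i},\qquad i=1,\dots,n.$$
\emph{Liouville integrability} is the existence of $n$ independent first integrals in involution. To a solution $\phi$ one attaches the variational equations $(\mathrm{VE}_p)$, $p\geq1$, their differential Galois groups $G_p$ over the field $\C\langle\phi\rangle$ generated by $\phi$, and the Lie algebras $\g_p$ of these groups. By the theorem of Morales, Ramis and Sim\'o \cite{MR,MRS}, integrability forces every $\g_p$ to be abelian. Aparicio-Monforte, Dreyfus and Weil \cite{ADW} turned this condition into a procedure that tests one order after another.

The conclusion of \cite{ADW} points to two gaps in the theory. First, no rule says at which order the tests may stop. Second, a system that passes all the tests along one solution need not be integrable. The expectation expressed there is that some other solution would then reveal the obstruction. We treat both questions for a \emph{generic} solution, that is, one whose initial point avoids a countable union of proper subvarieties (see \S\ref{sec:generic}). Our main result confirms the expectation for all rational potentials in the plane.

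\begin{maintheorem}\label{thmA}
Let $H=\frac12(p_1^2+p_2^2)+V(q_1,q_2)$ with $V\in\C(q_1,q_2)$, and let $\phi$ be a generic solution. The following are equivalent.
\begin{enumerate}
\item[(i)] The Lie algebra $\g_3$ is abelian.
\item[(ii)] All the Lie algebras $\g_p$ are abelian.
\item[(iii)] There is a first integral $F$, independent of $H$, such that $dF$ is rational.
\end{enumerate}
In this case one may take $F=F_0+\sum_j c_j\log f_j$, where $F_0\in\C(q,p)$, $c_j\in\C$, and the $f_j$ are the irreducible factors of the denominator of $V$. If $V$ is a polynomial, one may take $F$ polynomial.
\end{maintheorem}

There is no hypothesis of reality, homogeneity or non-resonance. The statement is sharp in three respects: the order three cannot be lowered, the logarithms cannot be omitted, and the theorem fails for complex polynomial potentials with three degrees of freedom. The stopping question has an answer in every dimension.

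\begin{maintheorem}\label{thmB}
Let $X$ be a rational vector field on an algebraic variety, and let $d$ be the dimension of the Zariski closure of a generic solution. If $\g_N$ is abelian along this solution for $N=\lfloor d(d+1)(d+3)/4\rfloor$, then all the $\g_p$ are abelian. For a Hamiltonian system with $n$ degrees of freedom, the order $n(n+1)(2n-1)$ suffices.
\end{maintheorem}

To our knowledge, sufficiency of the Galoisian conditions was previously established only within special families. There one lists the members that pass the tests and exhibits a first integral for each; see for instance Maciejewski and Przybylska \cite{MP3} and Combot \cite{Co} for homogeneous potentials.

Our approach belongs to the non-linear Galois theory of Malgrange \cite{Ma}. Casale \cite{Ca09} used this theory to reprove the Morales-Ramis-Sim\'o theorem. Casale \cite{Ca08}, and then Casale and Weil \cite{CW}, combined it with the classification of pseudogroups of the plane to prove the irreducibility of Painlev\'e equations. We use the same kind of case analysis. We also rely on the theorem of Loray, Pereira and Touzet \cite{LPT} on flat connections of rank two, and on a time-reversal argument of Maciejewski and Przybylska \cite{MP}. Looking at leading terms in isotropic coordinates is a classical device, found in Birkhoff's work \cite{Bi}.

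The plan of the proofs is as follows. Along a generic solution, the $\g_p$ are the jets of the isotropy of a single Lie algebra of vector fields, which is defined by linear differential equations. Theorem~\ref{thmB} then becomes a statement about differential modules. In Theorem~\ref{thmA}, the difficulty is that an abelian isotropy may sit inside a non-abelian algebra such as $\fsl$. We show that such an algebra gives a flat connection on the whole phase space, and that this connection comes from a curve. At infinite momentum the motion is free. This forces the map to the curve to be linear in the momenta, and its square then yields a first integral.

\medskip
\noindent\textbf{Structure of the paper.} Section~2 collects known material. Section~3 proves Theorem~\ref{thmB}. Section~4 studies flat connections on the phase space of a planar potential, and Section~5 deduces Theorem~\ref{thmA}. Section~6 gives the examples that delimit both theorems.

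\section{The Morales-Ramis-Sim\'o Condition along a Generic Solution}

\subsection{Generic Solutions and Variational Equations}\label{sec:generic}

Let $X$ be a non-zero rational vector field on a smooth irreducible variety $M$ of dimension $m$. Choose a countable algebraically closed field $k\subset\C$ over which they are defined, and put $K=k(M)$. A point $z\in M(\C)$ is \emph{generic} if it lies on no proper subvariety defined over $k$. Evaluation at $z$ then embeds $K$ in $\C$. A \emph{generic solution} is the solution $\phi$ through such a point.

The field $\C\langle\phi\rangle$ is the function field of the Zariski closure of $\phi$. The Picard-Vessiot extension of $(\mathrm{VE}_p)$ is generated over it by the derivatives of order at most $p$ of the flow with respect to the initial point. We use \cite{PS} for linear differential Galois theory.

\subsection{The Malgrange Lie Algebra}

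Let $R_p$ be the bundle of $p$-frames, i.e.\ of $p$-jets of invertible germs $(\C^m,0)\to M$. A vector field $\xi$ on $M$ prolongs to a vector field $\xi^{(p)}$ on $R_p$. Let $\cI_p\subset k(R_p)$ be the field of first integrals of $X^{(p)}$. The \emph{Malgrange Lie algebra} $\fL$ consists of the formal vector fields at $z$ whose prolongations kill all the $\cI_p$. We write $\fL^{(j)}$ for the fields in $\fL$ that vanish to order at least $j$ at $z$.

Fix a transcendence basis of $K$ over $k$, with derivations $\partial_1,\dots,\partial_m$. Let $\cJ$ be the $K$-space of linear differential expressions $\sum a_{i\alpha}\partial^\alpha\xi_i$ in the components of $\xi$, and let $\cJ_p$ be the expressions of order at most $p$. The following facts are known in the language of groupoids \cite{Ma,Ca09,CW,CD}. We recall the proof in the form we need.

\begin{proposition}\label{prop:mal}
\begin{enumerate}
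\item The algebra $\fL$ contains $X$. It preserves every $X$-invariant function, tensor field or subbundle of a natural bundle whose coefficients are algebraic over $K$. In particular it commutes with $X$.
\item There is a subspace $\cR\subset\cJ$, stable under the $\partial_i$, such that $\fL=\mathrm{Hom}_K(\cM,\C)$ for $\cM=\cJ/\cR$. If $\cM_p$ is the image of $\cJ_p$, then $\dim_K\cM_0$ is the dimension of the Zariski closure of $\phi$.
\item For all $p$ we have $\g_p\simeq\fL^{(1)}/\fL^{(p+1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The components of an invariant object in a frame are first integrals of some $X^{(p)}$, so they are algebraic over $\cI_p$. This gives (1).

For $f\in\cI_p$, the map $\xi\mapsto\xi^{(p)}f$ is an element of $\cJ_p\otimes_Kk(R_p)$. The span of these elements is stable under changes of frame, so it comes from a subspace $\cR_p\subset\cJ_p$. Total derivations commute with prolongations and send $\cI_p$ into $\cI_{p+1}$. Hence $\partial_i\cR_p\subset\cR_{p+1}$.

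Let $r$ be a formal frame at $z$, generic over $k$, and let $Z_p\subset R_p$ be the Zariski closure of its orbit. By Bonnet's theorem \cite{Bo}, the closure of a generic orbit is a component of a level set of the rational first integrals. So $T_rZ_p$ is the space of $p$-jets annihilated by $\cR_p$. The maps $Z_{p+1}\to Z_p$ are dominant, hence submersive at $r$, and so $\cR_{p+1}\cap\cJ_p=\cR_p$. Put $\cR=\bigcup\cR_p$. A formal field annihilated by $\cR$ at $z$ is annihilated identically, because $\cR$ is stable under the $\partial_i$. This gives (2).

Finally, $\C(Z_p)$ is the Picard-Vessiot field of $(\mathrm{VE}_p)$. Thus $Z_p\to Z_0$ is generically a $G_p$-torsor, and $\g_p$ is its vertical tangent space at $r$. This gives (3).
\end{proof}

In particular, whether $\g_p$ is abelian depends neither on $z$ nor on $k$. We enlarge $k$ when convenient.

\subsection{Flat Connections of Rank Two}

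We consider flat connections up to rational gauge transformations. For an $\fsl$-connection $\nabla$, we write $\ad\nabla$ for the adjoint connection, of rank three. We need the following consequence of \cite[Theorem E]{LPT}.

\begin{theorem}[Loray, Pereira and Touzet]\label{thm:LPT}
Let $\nabla$ be a flat meromorphic $\fsl$-connection on a projective manifold $Y$. Assume that it is not regular singular and that its Galois group is not virtually abelian. Then there are a rational map $x\colon Y\dashrightarrow C$ to a curve and a meromorphic connection $\nabla_0$ on $C$ such that $\ad\nabla\simeq x^*\ad\nabla_0$.
\end{theorem}

At an irregular point $x=\infty$, the exponential parts of $\ad\nabla_0$ are $0$ and $\pm R(x)$, where $R$ is a polynomial in $x^{1/2}$. Its degree $s\in\frac12\mathbb{Z}$ in $x$ is the \emph{slope}.

\begin{lemma}\label{lem:slope}
Assume that $C=\mathbb{P}^1$, that $\ad\nabla_0$ has trivial monodromy and exactly one irregular point, and that its Galois group is not abelian. Then $s\geq3/2$.
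\end{lemma}

\begin{proof}
In $\mathrm{PSL}_2$, the product of the formal monodromy and the $2s$ Stokes matrices is trivial. If $s=1/2$, an antidiagonal matrix would be triangular, which is impossible. If $s=1$, the product of an upper and a lower unipotent matrix is diagonal, so both are trivial. The Galois group is then diagonal by Ramis's density theorem \cite[Chapter 8]{PS}.
\end{proof}

\section{A Stopping Criterion}

\subsection{A Lemma on Differential Modules}

\begin{lemma}\label{lem:stop}
Let $(E,\delta)$ be a differential module, of any dimension, over a differential field of characteristic zero. Let $A\subset E$ be a subspace of dimension at most $d$, and put $\cN=A\otimes E+E\otimes A$. Let $b\in E\otimes E$ be skew-symmetric. If $\delta^jb\in\cN$ for $0\leq j\leq d(d+1)(d+3)/4$, then $\delta^jb\in\cN$ for all $j$.
\end{lemma}

\begin{proof}
Define subspaces by $A_0=A$ and $A_{j+1}=\{a\in A:\delta a\in A_j\}$. They decrease strictly until they reach a $\delta$-stable subspace. Dividing $E$ by that subspace does not affect the statement. So we may assume that $A_e=0$ for some $e$, which we take minimal. We may also assume that $\dim A=d\geq1$.

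Put $c=\dim A/A_1$, so that $e\leq d-c+1$, and let $B=A+\delta A+\dots+\delta^eA$. The first step in this sum raises the dimension by $c$, and $\delta$ maps each successive quotient onto the next. Hence
$$\dim B/A\leq ec\leq(d+1)^2/4.$$

Let $\cN_j$ be the space of skew tensors $b$ with $b,\delta b,\dots,\delta^jb\in\cN$. We claim that $\cN_e\subset B\otimes B$. For a linear form $\eta$ on $E$, write $b(\eta)=(1\otimes\eta)b$. If $\eta$ vanishes on $B$, then $\delta^i\eta$ vanishes on $A$ for $i\leq e$. So, for $b\in\cN_e$ and $i\leq e$,
$$\delta^i\bigl(b(\eta)\bigr)=\sum_{l=0}^i\binom il(\delta^lb)(\delta^{i-l}\eta)\in A.$$
Thus $b(\eta)\in A_e=0$. This shows that $b\in E\otimes B$, and skew-symmetry gives the claim.

It follows that $\dim\cN_e\leq d(d-1)/2+d(d+1)^2/4$. Since $\cN_{j+1}=\{b\in\cN_0:\delta b\in\cN_j\}$, the $\cN_j$ decrease strictly until they become constant. They are therefore constant from the index $e+\dim\cN_e$ on, and this index is at most $d(d+1)(d+3)/4$.
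\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

The components of the Lie bracket are the skew tensors
$$b_i=\sum_j(\xi_j\otimes\partial_j\xi_i-\partial_j\xi_i\otimes\xi_j)\in\cM\otimes_K\cM.$$
By Proposition~\ref{prop:mal}, $\fL^{(1)}$ is the annihilator of $\cM_0$. So $\g_p$ is abelian if and only if
\begin{equation}\label{eq:ab}
\partial^\alpha b_i\in\cM_0\otimes\cM+\cM\otimes\cM_0\qquad\text{for all }i\text{ and all }|\alpha|\leq p.
\end{equation}
Adjoin independent constants $t_1,\dots,t_m$ to $K$ and put $\delta=\sum t_j\partial_j$. Comparing coefficients of monomials in $t$, we see that \eqref{eq:ab} is equivalent to the same condition on $\delta^jb_i$ for $j\leq p$. Lemma~\ref{lem:stop}, with $A=\cM_0$, gives the first assertion. In the Hamiltonian case $d\leq2n-1$, which gives the second. \qed

\section{Flat Connections on the Phase Space of a Planar Potential}\label{sec:planar}

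Let $V$ be a non-constant rational potential. We use the coordinates
$$u=(q_1+iq_2)/\sqrt2,\qquad v=(q_1-iq_2)/\sqrt2,\qquad P=\dot u,\qquad Q=\dot v.$$
Then $\omega=d(Q\,du+P\,dv)$ is the symplectic form, and
$$H=PQ+V,\qquad X=X_0-V_v\partial_P-V_u\partial_Q,\qquad X_0=P\partial_u+Q\partial_v.$$
Let $S\subset\C^2$ be the complement of the polar curve $\prod f_j=0$ of $V$, and let $M=S\times\C^2$. Time reversal $\sigma\colon(P,Q)\mapsto(-P,-Q)$ changes the signs of $X$ and $\omega$. The words \emph{even} and \emph{odd} refer to $\sigma$.

\subsection{The Generic Energy Level}

The number $h=H(z)$ is transcendental over $k$. The level $M_h=\{PQ=h-V\}$ is a smooth affine threefold on which $X$ has no zero. Its function field over $k(h)$ is $K$. So an object on $M_h$ defined over the algebraic closure of $k(h)$ may be regarded as an algebraic object on $M$.

Regular functions on $M_h$ are Laurent polynomials in $P$ with coefficients regular on $S$. The open set $P\neq0$ is $S\times\C^*$. Its complement is a non-empty smooth divisor with equation $P=0$, whose meridians are homotopic to the loop in $\C^*$. This has three consequences.
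\begin{itemize}
\item The projection induces an isomorphism $\pi_1(M_h)\simeq\pi_1(S)$.
\item Every invertible regular function on $M_h$ is a function on $S$.
\item Every closed regular $1$-form on $M_h$ is $dF_0+\sum c_j\,df_j/f_j$, with $F_0$ regular and unique $c_j\in\C$.
\end{itemize}
The first two remain true when $S$ is replaced by a finite \'etale cover. The next lemma adapts an argument of \cite{MP}.

\begin{lemma}\label{lem:darboux}
If $M_h$ contains an $X$-invariant algebraic surface, then there is a rational first integral independent of $H$. It may be taken polynomial if $V$ is a polynomial.
\end{lemma}

\begin{proof}
Invariant surfaces of a given degree form a constructible set over $k(h)$, so one of them is defined over the algebraic closure of $k(h)$. Its Zariski closure over $k$ in $M$ is an invariant hypersurface $f=0$ on which $H$ is not constant, with $f\in k[u,v,P,Q]$ irreducible. Invariance forces $f$ to involve the momenta. We have $Xf=(\Lambda_0+\Lambda_1)f$, where $\Lambda_i\in k(u,v)[P,Q]$ is homogeneous of degree $i$ in the momenta.

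Write the part of $f$ of top degree in the momenta as $gf_0$, with $g\in k[u,v]$ and $f_0$ primitive over $k[u,v]$. Then $X_0f_0=(\Lambda_1-X_0g/g)f_0$. The factor is a polynomial by Gauss's lemma, and it vanishes because $X_0$ is locally nilpotent. So $X(f/g)=\Lambda_0f/g$. As $\Lambda_0$ is even, $f\,\sigma^*f/g^2$ is a first integral. It vanishes on $f=0$, so it is independent of $H$. If $V$ is a polynomial, local nilpotency gives $\Lambda_1=0$ directly, and we use $f\,\sigma^*f$.
\end{proof}

\emph{For the rest of this section, we assume that there is no rational first integral independent of $H$.} Then every proper invariant closed subset of $M_h$ has codimension at least two. Invariant rational tensors on $M_h$ are therefore regular, algebraic first integrals on $M_h$ are constant, and $\C\langle\phi\rangle=\C(M_h)$.

\subsection{Three Places at Infinite Momentum}

We use three discrete valuations, which we denote by $+$, $-$ and $\infty$ and describe by their degree functions. On $\C(M_h)=\C(u,v)(P)=\C(u,v)(Q)$, let $\deg_+$ and $\deg_-$ be the degrees in $P$ and in $Q$. On $K$, let $\deg_\infty$ be the total degree in $(P,Q)$.

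Put $\Xt=X/P$; at the place $-$, exchange $P$ and $Q$ here and below. This derivation preserves the valuation ring, and $\Xt P/P$ lies in the maximal ideal. On the three residue fields it induces
$$\Xb=\partial_u,\qquad \Xb=\partial_v,\qquad \Xb=\partial_u+(Q/P)\partial_v.$$
The integral curves of $\Xb$ are the lines $v=\mathrm{const}$, the lines $u=\mathrm{const}$, and arbitrary lines, respectively. Any finite extension of one of these valued fields embeds in a Puiseux field $\kappa((P^{-1/N}))$, with $\kappa$ finite over the residue field. The derivation $\Xt$ extends to it with the same properties, and we always extend scalars in this way.

An \emph{$X$-module} is a finite-dimensional differential module for the derivation $X$.

\begin{definition}
An $X$-module is \emph{unipotent} at a place if it has an $\Xt$-stable lattice whose reduction is an iterated extension of trivial $\Xb$-modules.
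\end{definition}

This property is preserved by tensor constructions, subquotients and extension of scalars. It is also preserved by extensions of modules, as one sees by multiplying the lattice of the submodule by a large power of $P$.

\begin{lemma}\label{lem:unip}
\begin{enumerate}
\item If $E$ is unipotent at a place, then the reduction of every stable lattice of $E$ is an iterated extension of trivial modules.
\item If moreover $\Xt w=ew$ for a non-zero vector $w$ with coefficients in a Puiseux field, then $\deg e\leq0$, and the residue class of $e$ is $\Xb a/a$ for some $a\in\kappa^*$.
\item The cotangent bundle of $M$, with the Lie derivative $L_X$, is unipotent at the three places.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two stable lattices are joined by a chain of stable lattices with steps $P^{-1/N}\Lambda\subset\Lambda'\subset\Lambda$. Multiplication by $P^{-1/N}$ commutes with $\Xt$ on the reductions. So all the reductions have the same composition factors.

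(2) Multiply $w$ by a power of $P$ so that it becomes a primitive vector of the lattice. This changes $e$ by an element of the maximal ideal. Hence $\deg e\leq0$. Take for $a$ the coordinate of the reduction of $w$ in the first composition factor where it is non-zero.

(3) Use the basis $du$, $dv$, $dP/P$, $dQ/P$. The operator $P^{-1}L_X$ sends the first two elements to the last two, and it sends the last two to $-P^{-2}dV_v$ and $-P^{-2}dV_u$.
\end{proof}

We call a flat connection on $M_h$ \emph{smooth} if it has a model without poles outside a set of codimension two. We call it unipotent at a place if the underlying $X$-module is.

\begin{lemma}\label{lem:RS}
A smooth regular singular connection on $M_h$ that is unipotent at $+$ and $-$ has unipotent monodromy.
\end{lemma}

\begin{proof}
Since $\pi_1(M_h)=\pi_1(S)$, the connection is the pull-back of a regular singular connection on $S$ \cite{De}. By Lemma~\ref{lem:unip}(1), the latter has unipotent monodromy along a generic line $v=\mathrm{const}$. The loops in this line generate a normal subgroup of $\pi_1(S)$, which therefore acts trivially on each irreducible subquotient. The same holds for the lines $u=\mathrm{const}$. Each component of the polar curve is transverse to one of these two pencils, and the meridians of the polar curve generate $\pi_1(S)$. So all the irreducible subquotients are trivial.
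\end{proof}

\begin{corollary}\label{cor:conn}
The group $G_1$ is connected.
\end{corollary}

\begin{proof}
Let $K'$ be the algebraic closure of $\C(M_h)$ in the Picard-Vessiot field of $(\mathrm{VE}_1)$. As an $X$-module, $K'$ is a subquotient of a tensor construction on $(\mathrm{VE}_1)$. So it is unipotent at $\pm$, and it has an $X$-stable lattice along each surface of $M_h$.

No surface is invariant. If $K'$ were ramified along one, the successive $X$-derivatives of some element would have poles of unbounded order, contradicting the existence of this lattice. So $K'$ is a smooth connection with finite monodromy. It is trivial by Lemma~\ref{lem:RS}.
\end{proof}

\subsection{From a Flat Connection to a First Integral}

The following proposition is the main step in the proof of Theorem~\ref{thmA}. The connection in it is defined on the four-dimensional phase space, and not only on each energy level.

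\begin{proposition}\label{prop:key}
Let $\nabla$ be a flat $\fsl$-connection with coefficients in a field $\widetilde K$ obtained by adjoining to $K$ an algebraic function of $H$. Assume that:
\begin{enumerate}
\item[(a)] $\ad\nabla$ is smooth on $M_h$;
\item[(b)] $\ad\nabla$ is unipotent at the three places;
\item[(c)] on $M_h$, the semisimplification of $\ad\nabla$ is isomorphic to its pull-back by $\sigma$;
\item[(d)] the Galois group of $\nabla$ on $M_h$ is not virtually abelian.
\end{enumerate}
Then $M_h$ carries a non-zero closed rational $1$-form that vanishes on $X$.
\end{proposition}

\begin{proof}
A unipotent subgroup of $\mathrm{PSL}_2$ is abelian. So, by Lemma~\ref{lem:RS} and (d), $\ad\nabla$ is not regular singular on $M_h$. Theorem~\ref{thm:LPT}, applied to a projective model of $\widetilde K$, gives $\ad\nabla\simeq x^*\ad\nabla_0$, with $\nabla_0$ on a curve $C$. We take these data over $k$, so that $C$ and $\nabla_0$ do not depend on $h$. The connection $\ad\nabla_0$ is irregular, and its Galois group is not virtually abelian.

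\smallskip
\noindent\emph{Step 1: two estimates.} Consider any of the three places. First, the reduction $\bar x$ of $x$, which is a point of $C$ over the residue field, satisfies
\begin{equation}\label{eq:finite}
\Xb\bar x=0.
\end{equation}
Otherwise a basis pulled back from $C$ would span a stable lattice whose reduction is the pull-back of $\ad\nabla_0$ by a map that is non-constant along the integral curves of $\Xb$. This reduction is irregular, contrary to Lemma~\ref{lem:unip}(1).

Second, suppose that $C=\mathbb{P}^1$, that $x=\infty$ is an irregular point of slope $s$, and that $\deg x>0$. Series in $x^{-1/2}$ converge in a Puiseux field. So the formal decomposition of $\ad\nabla_0$ gives a vector $w$ with $\Xt w=ew$, where
\begin{equation}\label{eq:eigen}
e=\bigl(R'(x)+\mu/x\bigr)\,\Xt x,\qquad\mu\in k.
\end{equation}
Lemma~\ref{lem:unip}(2) yields
\begin{equation}\label{eq:infinite}
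\deg(Xx)\leq1-(s-1)\deg x.
\end{equation}

\smallskip
\noindent\emph{Step 2: reduction to a regular function $x$.} If $x|_{M_h}$ depended only on $(u,v)$, it would be constant, by \eqref{eq:finite} at $+$ and $-$. So $x$ is non-constant on a generic fibre $\C^*$ of $M_h\to S$. The monodromy of $\ad\nabla$ on this fibre is trivial. Hence the monodromy of $\ad\nabla_0$ is finite, and so is that of $\ad\nabla$ on $M_h$.

Replace $C$ by the finite cover that kills the first monodromy. Let $S'\to S$ be the finite Galois \'etale cover that kills the second, and put $M_h'=M_h\times_SS'$. Both covers are defined over $k$, and $x$ lifts to $M_h'$. The new curve $C$ is dominated by $\C^*$, so $C=\mathbb{P}^1$.

By (a), no surface of $M_h'$ is mapped to an irregular point. If there were two irregular points, we could place them at $0$ and $\infty$. Then $x$ would be invertible, hence a function on $S'$, which has been excluded. So there is only one, and we place it at $\infty$. Now $x$ is a regular function on $M_h'$, and $s\geq3/2$ by Lemma~\ref{lem:slope}.

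Put $y=Xx$, a non-zero regular function. By \eqref{eq:finite} and \eqref{eq:infinite} we have $\deg_\pm y\leq0$. So $y$ is a function on $S'$, and \eqref{eq:infinite} becomes
\begin{equation}\label{eq:sd}
(s-1)\deg_\pm x\leq1.
\end{equation}
One of the degrees $\deg_\pm x$ is positive, say $\deg_+x$. In particular $s\leq2$.

The generic fibre of $x$ on $M_h'$ is irreducible. Indeed, the same arguments apply to the Stein factorization of $x$. If that factorization were non-trivial, the slope on the intermediate curve would be at least $2s\geq3$.

\smallskip
\noindent\emph{Step 3: $x$ is linear in the momenta.} Let $\tau$ be $\sigma$ or a deck transformation of $S'$. By (c), the semisimplification of $\ad\nabla$ on $M_h'$ is a pull-back both by $x$ and by $\tau^*x$. By (d), its Galois group is infinite. It is trivial on a generic fibre of $x$, so $\tau^*x$ must be constant on this fibre. Hence $\tau^*x$ is a M\"obius transform of $x$. This transform is affine, because $\tau^*x$ is regular and no function $x-c$ is invertible.

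Since $y$ is even and non-zero, $x$ is not even. So $x-c$ is odd for some constant $c$. By \eqref{eq:sd} its degrees are at most $2$, and therefore
$$x=c+gP+fQ,$$
with $f$ and $g$ regular on $S'$ and $g\neq0$.

On a generic fibre $\C^*$, the exponential parts of $\ad\nabla$ at $P=\infty$ are $0$ and $\pm R(x)$, modulo bounded terms. By (c), this set is stable under $P\mapsto-P$. This excludes $s=3/2$, so $s=2$. After an affine change of $x$ defined over $k$, we have $R(x)=x^2$. The same symmetry then gives $c=0$. We obtain
\begin{equation}\label{eq:beta}
X(x^2)=2\beta(X),\qquad\text{where}\quad\beta=gy\,du+fy\,dv\neq0.
\end{equation}
It remains to show that $x$ is rational on $M_h$ and that $\beta$ is closed.

\smallskip
\noindent\emph{Step 4: $\beta$ does not depend on $h$.} By \eqref{eq:eigen} and Lemma~\ref{lem:unip}(2) at $+$, we have $2gy=\partial_ua/a$ for an algebraic function $a$. Regard $v$ as a constant, so that $S'$ gives a curve $\Gamma$ defined over the algebraic closure of $k(v)$. Taking a norm, we see that a positive integer multiple of $gy\,du$ is the logarithmic differential of a function on $\Gamma$, with coefficients in a larger field of constants. This function is invertible, because $gy$ is regular.

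Up to constant factors, the invertible functions on a curve are defined over any algebraically closed field of definition. So $gy$ is algebraic over $k(u,v)$. The same holds for $fy$, by the argument at $-$ if $f\neq0$. Thus \eqref{eq:beta} is an identity between algebraic functions on $M$, and its right-hand side is homogeneous of degree one in the momenta.

\smallskip
\noindent\emph{Step 5: $\beta$ is closed.} We now use the place $\infty$. If $\deg_\infty x\leq0$, then \eqref{eq:finite} gives $\deg_\infty X(x^2)<1$, contrary to Step 4. So $\deg_\infty x>0$ and $\deg_\infty Xx=1-\deg_\infty x$. In particular $X_0$ kills the leading term of $x$.

The functions $f$ and $g$ are linear combinations of functions in $k(S')$ with coefficients algebraic in $H$. So this leading term is $(PQ)^j(g_0P+f_0Q)$, with $j\in\mathbb{Q}$ and $f_0,g_0\in k(S')$. The equation $X_0(g_0P+f_0Q)=0$ reads
$$\partial_ug_0=\partial_vf_0=\partial_vg_0+\partial_uf_0=0.$$
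Hence $f_0$ and $g_0$ are affine functions of $(u,v)$. By Step 3, a deck transformation multiplies the odd function $x$ by a root of unity. It fixes the leading term, so it fixes $x$. Therefore $x$ is rational on $M_h$, and $\beta$ is a rational form on $\C^2$.

By \eqref{eq:eigen} and Lemma~\ref{lem:unip}(2) at $\infty$, the restriction of $2\beta$ to a generic line is the logarithmic differential of an algebraic function. It has only simple poles, with rational residues. Being rational numbers, these residues are constant along each irreducible polar curve $\varphi_j=0$ of $\beta$. So, for suitable $r_j\in\mathbb{Q}$, the form $\beta-\sum r_j\,d\varphi_j/\varphi_j$ has no finite pole on a generic line and at most a simple pole at infinity. It vanishes on a generic line, hence identically.

The form $d(x^2)-2\beta$ is thus closed and rational on $M_h$, and it vanishes on $X$. It is non-zero because $x$ depends on $P$.
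\end{proof}

\section{The Converse to the Morales-Ramis-Sim\'o Theorem}

We now prove Theorem~\ref{thmA}, with the notation of Section~\ref{sec:planar}. The implication (ii)$\Rightarrow$(i) is trivial.

Assume (iii). A field $\xi\in\fL^{(1)}$ preserves $\omega$, $H$ and $dF$. The function $\xi F$ is then constant, and it vanishes at $z$. So the Hamiltonian of $\xi$ commutes with $H$ and $F$, and is a function of them. Any two such fields commute, which gives (ii).

From now on we assume (i). If there is a rational first integral independent of $H$, then (iii) holds, and Lemma~\ref{lem:darboux} gives the assertion on polynomial potentials. So we assume that there is none. We must find a first integral $F_0+\sum c_j\log f_j$ with some $c_j\neq0$. This will also show that $V$ is not a polynomial.

\subsection{The Transverse Algebra}

Near $z$, choose local first integrals $\varepsilon=H-h$, $w_1$, $w_2$ as coordinates on the space of orbits. The elements of $\fL$ commute with $X$ and kill $H$. They project to a Lie algebra $\fL'$ of formal vector fields in $(w_1,w_2)$ that depend on the parameter $\varepsilon$. Since $X\in\fL$, the fields of $\fL'$ that vanish at the base point come from $\fL^{(1)}$. By (i):
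\begin{equation}\label{eq:comm}
\text{the bracket of two fields of $\fL'$ that vanish at the base point has zero $3$-jet.}
\end{equation}
Let $\fa$ be the restriction of $\fL'$ to $\varepsilon=0$, and let $\fa_0$ be its isotropy subalgebra. The algebra $\fa$ preserves the area form $\omega$. It is transitive, because $\phi$ is Zariski dense in $M_h$. We also need the space
$$\fk=\{\xi:\ \text{some element of }\fL'\text{ has the form }\varepsilon\xi+O(\varepsilon^2)\},$$
which is stable under brackets with $\fa$.

The linear parts of $\fa_0$ form the Lie algebra of the Galois group $G^\perp\subset\mathrm{SL}_2$ of the normal variational equation. This group is connected by Corollary~\ref{cor:conn}, and abelian by (i). So it is trivial, $\mathbb{G}_a$ or $\mathbb{G}_m$.

Let $\cW$ be the space of rational $1$-forms $\alpha$ on $M_h$ with $\alpha(X)=0$ and $L_X\alpha=0$. It has dimension $2$, $1$ or $0$ in these three cases. For $\alpha\in\cW$, the ratio $d\alpha/\omega$ is a first integral on $M_h$, hence a constant. Let $\cC\subset\cW$ be the subspace of closed forms. Both spaces are defined over $k(h)$, so $\fL'$ preserves the corresponding forms on every level near $M_h$.

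\subsection{The Case of a Closed Invariant Form}

\begin{proposition}\label{prop:closed}
If $\cC\neq0$, there is a first integral $F_0+\sum c_j\log f_j$ with $F_0$ rational and constants $c_j$ that are not all zero.
\end{proposition}

\begin{proof}
Each element of $\cC$ has the form $dF_0+\sum c_j\,df_j/f_j$. If all the $c_j$ vanish, then $F_0$ is a first integral on $M_h$, so the form is zero. Hence $\cC$ has no non-zero odd element. The product of two independent elements of $\cW$ is a non-zero constant multiple of $\omega$, which is odd. So $\dim\cC=1$.

Number the $f_j$ so that a generator of $\cC$ has $c_1=1$. This generator is defined over $k(h)$ and comes from an even form on $M$,
$$\alpha=dF_0+\sum c_j(H)\,df_j/f_j,\qquad\alpha(X)=0.$$
We must show that the rational functions $c_j(H)$ are constant. Suppose they are not. We have
$$L_X\alpha=-\lambda\,dH,\qquad\lambda=\sum c_j'(H)\,Xf_j/f_j.$$
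The odd function $\lambda$ does not belong to $X\C(M_h)$. Indeed, if $\lambda=X\psi$, then $\sum c_j'(h)\,df_j/f_j-d\psi$ is a non-zero element of $\cC$ whose first coefficient vanishes.

Choose an odd rational form $\theta$ on $M$ with $\theta(X)=0$ and $\alpha\wedge\theta=\omega$ on the levels. Then $L_X\theta\equiv\mu\alpha$ modulo $dH$, with $\mu$ even. The group $G_1$ acts on the span of $dH,\alpha,\theta$ by unipotent triangular matrices. The two entries next to the diagonal are the additive characters attached to the primitives of $\lambda$ and $\mu$.

Suppose that $\mu\notin X\C(M_h)$. By parity, no non-trivial constant combination of $\lambda$ and $\mu$ lies in $X\C(M_h)$. The two characters are then independent, so $\g_1$ is not abelian. This contradicts (i).

So $\mu=X\psi$, and $\cW$ has the basis $\alpha$, $\theta-\psi\alpha$, whose second element is not closed. The fields preserving this coframe form a non-abelian Lie algebra of dimension two, which acts freely. It equals $\fa$ by transitivity, it contains $\fk$, and its derived algebra is the kernel of $\alpha$.

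The character attached to $\lambda$ is non-trivial, so there is $\xi_1\in\fk$ with $\alpha(\xi_1)\neq0$. Thus $\fk$ is an ideal of $\fa$ that is not contained in the derived algebra, and $\fk=\fa$. Choose $\xi_2\in\fk$ with $[\xi_1,\xi_2]\neq0$. The corresponding elements of $\fL'$ have bracket $\varepsilon^2[\xi_1,\xi_2]+O(\varepsilon^3)$. Its $2$-jet is non-zero, contrary to \eqref{eq:comm}.
\end{proof}

\subsection{The Remaining Case Does Not Occur}

Assume that $\cC=0$. Then $\dim\cW\leq1$, so $G^\perp$ is $\mathbb{G}_m$ or $\mathbb{G}_a$. We will construct a connection as in Proposition~\ref{prop:key}. That proposition gives $\cC\neq0$, and this contradiction will finish the proof of Theorem~\ref{thmA}.

\begin{lemma}\label{lem:three}
We have $\fk=0$. The algebra $\fa$ is either $\fsl$, or the algebra with basis $A,e_+,e_-$ and relations $[A,e_\pm]=\pm e_\pm$, $[e_+,e_-]=0$.
\end{lemma}

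\begin{proof}
Let $G^\perp=\mathbb{G}_m$, and take coordinates in which its Lie algebra is generated by the Hamiltonian $w_1w_2$. A field of $\fa$ that vanishes to order exactly two has a Hamiltonian with a cubic leading term. By transitivity, both partial derivatives of this cubic are multiples of $w_1w_2$, which forces the cubic to vanish. By transitivity again, no non-zero field vanishes to higher order. So $\fa_0=\C A$, and we may choose $e_\pm$ with $[A,e_\pm]=\pm e_\pm$. The bracket $[e_+,e_-]$ is a multiple of $A$, which gives the two algebras.

For $\xi\in\fk$, \eqref{eq:comm} shows that $[A,\xi]$ vanishes at the base point. Hence so does $\xi$. Since $\fk$ is stable under the transitive algebra $\fa$, we get $\fk=0$.

Now let $G^\perp=\mathbb{G}_a$. Then $\cW=\C\alpha$ with $d\alpha=\omega$. Choose coordinates with base point $(0,1)$ in which $\alpha=w_2\,dw_1$. The fields preserving $\alpha$ are
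\begin{equation}\label{eq:lift}
\xi_f=f(w_1)\,\partial_{w_1}-f'(w_1)\,w_2\,\partial_{w_2},\qquad[\xi_f,\xi_g]=\xi_{fg'-gf'}.
\end{equation}
By transitivity, the orders of vanishing of the $f$ with $\xi_f\in\fa$ form an initial segment of the non-negative integers. This segment contains $0,1,2$, because $\dim\fa\geq3$. If it contained $3$, there would be fields $\xi_f,\xi_g\in\fa_0$ with $fg'-gf'$ of order exactly four. Their bracket would have non-zero $3$-jet, contrary to \eqref{eq:comm}. So the orders are $0,1,2$. Hence $\fa\simeq\fsl$, and $\fa_0$ is spanned by a nilpotent element.

An element of $\fk$ preserves $\alpha$, so it is some $\xi_f$. By \eqref{eq:comm}, its value at the base point is fixed by $G^\perp$, which means that $f(0)=0$. Transitivity again gives $\fk=0$.
\end{proof}

The vanishing of $\fk$ lets us pass from one energy level to the whole phase space. Let $\cM'\subset\cM$ be spanned by the expressions $Y_1\cdots Y_j(\theta(\xi))$, where $\theta$ is a rational $1$-form with $\theta(X)=0$ and the $Y_i$ are rational vector fields tangent to the levels of $H$. The annihilator of $\cM'$ is the kernel of $\fL\to\fa$, so $\dim_K\cM'=3$. The equality $\fk=0$ says that this kernel also annihilates the derivatives of $\cM'$ in a direction transverse to the levels. Hence $\cM'$ is stable under all derivations of $K$.

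The dual $\cE$ of $\cM'$ is therefore a flat bundle of Lie algebras over an open subset of $M$. Its horizontal sections near $z$ form $\fL'\simeq\fa$. Connections of this kind are studied in \cite{ABC}.

\begin{lemma}\label{lem:E}
The connection $\cE$ is smooth on $M_h$, unipotent at the three places and $\sigma$-invariant. The Lie algebra of its Galois group on $M_h$ contains $\ad\fa$.
\end{lemma}

\begin{proof}
On $M_h$, $\cE$ is a rational subbundle of a bundle of jets of transverse vector fields. The flow of $X$ preserves this subbundle and its connection. Their singular locus is thus invariant, so it has codimension at least two. The map $\sigma$ preserves the fields $\cI_p$ and the definition of $\cM'$, so it preserves $\cE$.

Since $\fL$ commutes with $X$, the action of $X$ on $\cM$ is the Lie derivative. So the $X$-module $\cM_j/\cM_{j-1}$ is a quotient of $\mathrm{Sym}^j(TM)\otimes T^*M$. By Lemma~\ref{lem:unip}(3), each $\cM_j$ is unipotent at the three places. Hence so are $\cM'$ and $\cE$.

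By Chevalley's theorem, the Galois group of $\cE$ on $M_h$ is the stabilizer of a line in a tensor construction on $\fa$. This line corresponds to a horizontal subbundle, which may be taken over the algebraic closure of $k(h)$. The subbundle is $X$-invariant, so $\fL$ preserves it by Proposition~\ref{prop:mal}(1). Since $\fL$ acts on horizontal sections through $\ad\fa$, the last assertion follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmA}]
The isotropy subalgebras form a rational line subbundle of $\cE$. If $G^\perp=\mathbb{G}_m$, the two invariant lines of the normal variational equation are defined over a finite extension of $k(h)$. So the lines $\C e_\pm$ give line subbundles $\cL_\pm\subset\cE$ over a field $\widetilde K$ as in Proposition~\ref{prop:key}.

Suppose that $\fa\simeq\fsl$. In both cases of Lemma~\ref{lem:three}, $\cE$ has a non-zero nilpotent section over $\widetilde K$, so it is a split form of $\fsl$. Hence $\cE=\ad\nabla$ for a flat $\fsl$-connection $\nabla$. Lemma~\ref{lem:E} gives (a)--(d).

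Suppose that $[e_+,e_-]=0$. The lines $\C e_\pm$ are the only one-dimensional ideals of $\fa$. So the $\cL_\pm$ are horizontal, and $\sigma$ permutes them. They are dual to each other on $M_h$, because $\omega(e_+,e_-)$ is constant. Let $\nabla$ be the traceless part of the rank two connection $\cE/\cL_-$. On $M_h$, the semisimplification of $\ad\nabla$ is $\cL_+\oplus\mathcal{O}\oplus\cL_-$, which gives (c). Conditions (a) and (b) follow from Lemma~\ref{lem:E}. So does (d), because $\fa$ acts on $\fa/\C e_-$ through a non-abelian algebra.

In both cases Proposition~\ref{prop:key} contradicts $\cC=0$.
\end{proof}

\section{Examples}

\subsection{Logarithms Are Needed}

For $V=v/u$, the function $F=P^2/2+\log u$ is a first integral. Along a solution of energy $h\neq0$ we have
$$u=c\,e^{-P^2/2},\qquad\frac{d}{dP}\Bigl(\frac vP\Bigr)=-\frac{hu}{P^2}.$$
The primitive of $e^{-P^2/2}/P^2$ is not elementary. So the solution is Zariski dense in $M_h$, and there is no rational first integral independent of $H$.

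\subsection{The Third Variational Equation Is Needed}

The potential $V=u^2v^4$ has no polynomial first integral independent of $H$; see \cite{LV} and the classification of monomial potentials in \cite{CMP}. By Theorem~\ref{thmA}, $\g_3$ is not abelian. We check that $\g_2$ is abelian.

We have $X(uQ)=PQ-2V$ and $X(vP)=PQ-4V$. So $\tau=(5uQ-3vP)/(2H)$ satisfies $X\tau=1$. Moreover, the form
$$\alpha=Q\,du+P\,dv-d(4uQ-2vP)$$
satisfies $\alpha(X)=0$ and $d\alpha=\omega$. The fields of $\fL^{(1)}$ preserve $H$, $\tau$, $\omega$ and $\alpha|_{M_h}$. In suitable Darboux coordinates $(H,\tau,w_1,w_2)$ they are therefore fields \eqref{eq:lift} with $f=O(w_1^2)$. The bracket of two such fields has zero $2$-jet.

\subsection{Three Degrees of Freedom}

Let $H=PQ+\frac12p_3^2+\frac12uq_3^2$. It has the first integrals
$$H,\qquad P,\qquad I=3Pv-2uQ+\tfrac12q_3p_3-uH/P,$$
and $P$ and $I$ do not commute. On a generic common level, $u$ is an affine function of time and $\ddot q_3=-uq_3$ is Airy's equation, whose Galois group is $\mathrm{SL}_2$. The parameter $P$ enters only through a rescaling of $u$. So all the derivatives of the flow lie in the Picard-Vessiot field of this equation. The base field $\C(t,q_3,\dot q_3)$ contains one solution. Hence every $G_p$ is a quotient of $\mathbb{G}_a$.

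Let $F$ be a first integral with rational differential. On a common level, $dF$ is a closed $\mathrm{SL}_2$-invariant form in the two integration constants of Airy's equation, so it vanishes. Thus $F$ is a function of $H$, $P$ and $I$. Three independent functions of $H,P,I$ cannot be in involution, so Theorem~\ref{thmA} does not extend to this system.

\subsection{The Stopping Order Must Grow with the Dimension}

Fix $r\geq2$, and consider on $\C^{r+3}$ the vector field
$$\dot t=1,\qquad\dot x=0,\qquad\dot y_i=\partial_x^{\,i-1}\sum_{j=0}^r\frac{x^j}{t-j}\quad(1\leq i\leq r),\qquad\dot w=\frac{y_1}{t+1}.$$
Put $\ell=\log(t+1)$, $\ell_j=\log(t-j)$ and $D_j=\int\ell_j\,d\ell$. The general solution is
$$y_i=\partial_x^{\,i-1}\sum_jx^j\ell_j+c_i,\qquad w=\sum_jx^jD_j+c_1\ell+c_0.$$
These iterated integrals are algebraically independent over $\C(t)$. Their Galois group acts by
$$\ell\mapsto\ell+b,\qquad\ell_j\mapsto\ell_j+a_j,\qquad D_j\mapsto D_j+a_j\ell+e_j.$$
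The subgroup fixing a generic solution, on which $x=x_0$, is given by
$$\sum a_jx^j=a_r(x-x_0)^r,\qquad\sum e_jx_0^j+c_1b=0.$$
Its derived group fixes the $y_i$ and adds to $w$ arbitrary multiples of $(x-x_0)^r$. So $\g_{r-1}$ is abelian and $\g_r$ is not. The bound in Theorem~\ref{thmB} therefore cannot be made independent of the dimension.

\section{Conclusion}

For rational potentials in the plane, the Morales-Ramis-Sim\'o criterion is complete. If there is no second first integral with rational differential, then almost every solution shows this by the third variational equation. In any dimension, the infinitely many conditions along a generic solution reduce to a single one.

Both theorems concern generic solutions. They give no bound on the order along a prescribed algebraic curve, and they do not by themselves provide an algorithm. The procedure of \cite{ADW} requires a base field in which rational solutions of linear differential equations can be computed, and we do not claim this for the field of a generic solution.

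Two questions are not settled here. The counterexample with three degrees of freedom uses an isotropic direction, so a converse may still hold for real potentials on Euclidean space in every dimension. Also, the optimal stopping order for vector fields lies between a linear and a cubic function of the dimension, and we do not know its exact growth.

\end{document}
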